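\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[equation]{Definition}

\newcommand{\p}{\partial}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}

\title{On the First Betti Number of Finite Volume Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the normalized first Betti number of a complete finite volume manifold of dimension $n\geq 4$ with $-a^2\leq\sec\leq -1$ is exponentially small in the injectivity radius. The pinching constant $a$ is arbitrary, the estimate depends only on $n$ and $a$, and cusps and short geodesics are allowed. For the finite covers of a closed manifold with $\sec\leq -1$, we obtain every decay rate below the real-hyperbolic rate $n-3$. This follows from a Price inequality for harmonic one-forms which has the optimal exponent and requires no pinching. The proofs replace integration by parts with a counting argument for the level sets of harmonic functions on the sphere at infinity.
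\end{abstract}

\tableofcontents

\section{Introduction}

DeGeorge and Wallach \cite{DW} showed that, outside the middle degree, the Betti numbers of a compact locally symmetric space with large injectivity radius are small compared with its volume. Di Cerbo and Stern \cite{DS17,DS19,DS20} developed a geometric approach to such estimates. It rests on \emph{Price inequalities}, which say that the $L^2$-norm of a harmonic form on a ball grows exponentially with the radius. For a closed real-hyperbolic $n$-manifold with $n\geq4$ and injectivity radius $R$, this gives $b^1(M)\leq Ce^{-(n-3)R}\Vol(M)$. In \cite{DS20} the estimate is extended to hyperbolic manifolds with cusps.

When the curvature varies in $[-a^2,-1]$, these arguments, like the earlier ones of Donnelly and Xavier \cite{DX}, need an upper bound on $a$ in terms of $n$. The obstruction is due to Anderson \cite{And}: for every $a>n-2$ there are simply connected manifolds with this pinching which carry nonzero $L^2$-harmonic one-forms. Hence no Price inequality follows from the curvature bounds alone. Even the vanishing of the first $L^2$-Betti number of a closed negatively curved manifold was listed as open in early 2026 \cite[Section 3]{DHT}. The Singer conjecture has since been proved in dimension four \cite{OAI}, and for fundamental groups which virtually embed in right-angled Artin groups \cite{Choi}. By approximation \cite{Luck}, these results give sublinear growth of Betti numbers in a fixed cofinal tower. The rate that follows from $L^2$-vanishing alone is $1/\log R$ \cite{CW}.

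In this paper we remove the restriction on the pinching in degree one, while keeping exponential decay. We use the notation of \cite{DS20}.

\begin{define}
Let $\inj_x$ be the injectivity radius of $M$ at $x$. For $S\subset M$, put $\inj_S=\inf_{x\in S}\inj_x$ and $V_{min}(S)=\inf_{x\in S}\Vol(B_{\inj_x}(x))$. Let $b^k(M)=\dim H^k(M;\IR)$, and let $b^1_2(M)$ be the dimension of the space of $L^2$-harmonic one-forms on $M$.
\end{define}

\begin{theorem}\label{A}
For every $n\geq4$ and $a\geq1$ there are constants $C,\delta>0$, depending only on $n$ and $a$, such that every complete finite volume $n$-manifold with $-a^2\leq\sec\leq-1$ satisfies
\[
b^1_2(M)\leq b^1(M)\leq C\int_Me^{-\delta\inj_x}dv.
\]
\end{theorem}

In particular, $b^1/\Vol\to0$ along any sequence of such manifolds whose $R$-thin parts have vanishing relative volume for each $R$. The manifolds need not have a common universal cover. We also obtain a variable curvature version, in degree one, of the cusped estimates of \cite{DS20}.

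\begin{corollary}\label{B}
Let $M$ be as in Theorem \ref{A}, and write $M=M_0\cup(\cup_iC_i)$, where $M_0$ is compact and the $C_i$ are disjoint horoball cusps. There are $C,\delta'>0$, depending only on $n$ and $a$, such that
\[
b^1_2(M)\leq b^1(M)\leq C\Vol(M)V_{min}(M_0)^{-\delta'}.
\]
\end{corollary}

Theorem \ref{A} and Corollary \ref{B} are proved in Section \ref{peaking}. For a closed oriented four-manifold, $b^3=b^1$ and $b^2=\chi-2+2b^1$. In this dimension Theorem \ref{A} therefore determines all normalized Betti numbers up to an exponentially small error.

The exponent $\delta$ given by the proof is very small. For the covers of one closed manifold, we recover the real-hyperbolic exponent, whatever the pinching.

\begin{theorem}\label{C}
Let $N$ be a closed manifold of dimension $n\geq4$ with $\sec\leq-1$, let $X$ be its universal cover, and let $0<s<n-3$. There is a constant $C=C(N,s)$ such that every closed and coclosed one-form $\alpha$ on a ball $B_R(x)\subset X$, $R\geq1$, satisfies
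\begin{equation}\label{price}
|\alpha(x)|^2\leq Ce^{-sR}\int_{B_R(x)}|\alpha|^2dv.
\end{equation}
Consequently, every finite cover $M$ of $N$ satisfies
\[
b^1(M)\leq C\int_Me^{-s\inj_x}dv\leq Ce^{-s\inj_M}\Vol(M).
\]
\end{theorem}

The proof is completed in Section \ref{towers}. The threshold $n-3$ in \eqref{price} is optimal: on real-hyperbolic space, the harmonic extension of a smooth boundary function has energy $O(e^{(n-3)R})$ on $B_R$. If a tower satisfies $\inj_{M_i}\geq c\log\Vol(M_i)-O(1)$, Theorem \ref{C} gives the power saving $b^1(M_i)=O(\Vol(M_i)^{1-cs})$.

Both theorems come from the same mechanism. A harmonic function whose energy grows slowly has nonconstant boundary values. When $n\geq4$, the level sets of two such boundary functions essentially cannot cross. If there are many of these functions, then many families of level sets must separate at the same place. Families that separate at the same place without crossing are forced to travel together, and this costs too much energy.

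The use of finite energy functions with connected level sides, and the one-dimensional nature of the boundary they define, are central to the qualitative proof in \cite{OAI}, which is the closest earlier work. That proof concludes by continuum theory, and we do not use its results. Our walls are related to Dunwoody's tracks \cite{Dun}, and the count is in the spirit of Birman and Series \cite{BS}. The passage from energy to oscillation on the boundary is familiar from Bourdon and Pajot \cite{BP}. Since level sets are essential here, we obtain no estimates in the degrees $2\leq k\leq n-2$ when $n\geq5$.

\section{Shadows and Walls}\label{prelim}

Throughout, $X$ is a complete simply connected manifold of dimension $n\geq4$ with $-a^2\leq\sec\leq-1$, and $h=(n-1)a$. Until the end of Section \ref{peaking}, the positive constants $C$ and $c$ depend only on $n$ and $a$.

We recall some consequences of comparison geometry; see \cite{BGS}. A ball of radius $t$ has volume at most $Ce^{ht}$, and its $1$-separated subsets have at most $Ce^{ht}$ points. The distance between two geodesics is convex. Every point on a side of a triangle, possibly with ideal vertices, is at distance less than $1$ from the union of the other two sides.

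A point $x$ identifies the ideal boundary $\p X$ with the round unit sphere in $T_xX$. When $x$ is understood, $\xi(t)$ denotes the ray from $x$ to $\xi\in\p X$, and a \emph{cap} is a ball in this round metric. The \emph{shadow} $O_x(y,\ell)$ is the set of $\xi$ whose ray meets the open ball $B_\ell(y)$. It is connected, and its diameter is at most $C_\ell e^{-d(x,y)}$. Its neighborhood of radius $c_\ell e^{-ad(x,y)}$ lies in $O_x(y,\ell+1)$. Thinness of triangles gives
\begin{equation}\label{center}
d(y,[x,x'])\geq\ell+1\quad\Longrightarrow\quad O_{x'}(y,\ell)\subset O_x(y,\ell+1).
\end{equation}
We write $P_t$ for a maximal $1$-separated subset of the sphere $S_t(x)$. The shadows $O_x(y,1)$, $y\in P_t$, cover $\p X$.

For harmonic functions we use the standard interior estimates
\begin{equation}\label{interior}
|df(y)|\leq C_\rho\|df\|_{L^2(B_\rho(y))},\qquad |df(y)|\leq C\|f\|_{L^1(B_1(y))}.
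\end{equation}
If $w\geq0$ is a convex function of a harmonic function, then
\begin{equation}\label{mono}
t\longmapsto e^{-(n-1)t}\int_{S_t(x)}w\,d\sigma\quad\text{is nondecreasing}.
\end{equation}
Indeed, $w$ is subharmonic and geodesic spheres have mean curvature at least $n-1$.

The next lemma selects a connected piece of each level set of a function. We call these pieces \emph{walls}.

\begin{lemma}\label{walls}
Let $Y$ be a connected, simply connected, locally finite simplicial complex, and let $u:Y\to\IR$ be continuous. Let $F^-,F^+$ be nonempty connected sets with $u\leq0$ on $F^-$ and $u\geq1$ on $F^+$. There are open sets $D_t$, $0<t<1$, and a function $\phi:Y\to[0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] The sets $D_t$, $Y\setminus D_t$ and $W_t:=\p D_t$ are connected, and $u=t$ on $W_t$.
\item[(b)] $\phi=0$ on $F^-$, $\phi=1$ on $F^+$, and $\{\phi>t\}\subset D_t\subset\{\phi\geq t\}$. Thus a connected set on which $\phi$ takes values above and below $t$ meets $W_t$.
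\item[(c)] Let $D'$ be a connected open set with connected complement and $\p D'\cap W_t=\emptyset$. If some point lies in both $D_t$ and $D'$, and some point lies in neither, then one of these two sets contains the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_t$ be the component of $\{u<t\}$ containing $F^-$, and let $D_t$ be the component of $Y\setminus\overline{A_t}$ containing $F^+$. Then $W_t\subset\p A_t\subset\{u=t\}$. The closure of every other component of $Y\setminus\overline{A_t}$ meets $\overline{A_t}$, so $Y\setminus D_t$ is connected. A simply connected complex is unicoherent: two closed connected sets which cover it have connected intersection. Hence $W_t=\overline{D_t}\cap(Y\setminus D_t)$ is connected.

The sets $D_t$ decrease with $t$, and $\phi(p)=\sup(\{0\}\cup\{t:p\in D_t\})$ satisfies (b).

For (c), the connected set $W_t$ misses one of $D'$ and $Y\setminus D'$. That set is connected, so it lies in $D_t$ or in $Y\setminus D_t$. The hypotheses leave only $D'\subset D_t$ or $Y\setminus D'\subset Y\setminus D_t$.
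\end{proof}

Suppose that $Y$ is the round sphere and $F^\pm$ are caps of small radius $\theta$. Then every wall has diameter at least $\theta$. Otherwise it would lie in a smaller cap, whose complement is connected and meets both $F^-$ and $F^+$.

\section{Harmonic Functions of Slow Growth}\label{slow}

Let $M=\Gamma\backslash X$ be a manifold of finite volume. Fix the constants
\[
\eps=\frac1{40ah^2},\qquad J=\lceil7/\eps\rceil,\qquad K=\lceil20h\rceil,\qquad L=60K^J.
\]
Let $r$ be an integer, large in terms of $n$ and $a$. Put $R=Lr$ and $\theta=e^{-2a\eps r}$, and for $0\leq j\leq J$ put
\[
\rho_j=20K^{J-j}r,\qquad\ell_j=10+J-j.
\]
Thus $R=3\rho_0$ and $\rho_J=20r$.

\begin{define}
A point $x\in X$ is \emph{slow} if there is a harmonic function $f$ on $B_R(x)$ with $|df(x)|=1$ and $\int_{B_R(x)}|df|^2dv\leq e^{\eps r}$.
\end{define}

Anderson's examples contain slow points for every large $r$. We show that slow points are rare in a manifold of finite volume.

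\begin{proposition}\label{rare}
Let $G\subset\{\inj\geq1\}\subset M$ be a finite $1$-separated set whose lifts are slow, and let $U$ be its $10r$-neighborhood. Then $\#G\leq Ce^{-\eps r}\Vol(U)$.
\end{proposition}

The proof occupies this section and the next. Let $\widetilde G\subset X$ be the preimage of $G$, which is also $1$-separated. Every choice attached to $x\in\widetilde G$ is made for one point in each orbit and transported by $\Gamma$. We drop $x$ from the notation when no confusion can result.

We measure boundary functions by
\[
E_j(u)=\sup_P\sum_{y\in P}\osc(u,O_x(y,\ell_j))^2,
\]
where $P$ runs over the $1$-separated subsets of $B_{\rho_j}(x)$.

\begin{lemma}\label{start}
For each slow point $x$ there is a continuous $u_0:\p X\to\IR$ with $E_0(u_0)\leq e^{2\eps r}$, such that $u_0\leq0$ on one cap of radius $2\theta$ and $u_0\geq1$ on another.
\end{lemma}

\begin{proof}
Put $u(\xi)=f(\xi(2\rho_0))$. For $y\in B_{\rho_0}(x)$, let $\omega(y)$ be the supremum of $|u-f(y)|$ on $O(y,\ell_0)$. Let $P_*$ be the union of the $P_t$ over the integers $0\leq t\leq2\rho_0$. For $z\in P_*$, let $g(z)$ be the supremum of $|df|$ on $B_{2\ell_0+5}(z)$. By \eqref{interior}, $\sum g(z)^2\leq Ce^{\eps r}$.

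Integration along a ray in $O(y,\ell_0)$, followed by Cauchy--Schwarz, gives
\[
\omega(y)^2\leq CR\sum_{z\in P_*,\ d(y,[x,z])\leq2\ell_0+2}g(z)^2.
\]
A given $z$ occurs for at most $CR$ points $y$ of a $1$-separated set $P$. Therefore
\begin{equation}\label{omega}
\sum_{y\in P}\omega(y)^2\leq CR^2e^{\eps r}.
\end{equation}

Let $\kappa>0$ be a small constant, and call $y\in S_{\eps r}(x)$ regular if $\omega(y)\leq\kappa$. By \eqref{omega}, the other points of this sphere have total area at most $C\kappa^{-2}R^2e^{\eps r}$. The sphere has area at least $ce^{3\eps r}$, so regular points exist. On the whole sphere we have
\[
|f(y)-f(x)|\leq\omega(y)+\omega(x)\leq CRe^{\eps r/2}.
\]
Suppose the values of $f$ at the regular points lie in an interval $I$ of length $4\kappa$. Applying \eqref{mono} to $w=\operatorname{dist}(f,I)$ gives
\[
\int_{B_1(x)}w\,dv\leq C\kappa^{-2}R^3e^{-3\eps r/2}.
\]
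For $\kappa$ small and $r$ large, \eqref{interior} then contradicts $|df(x)|=1$.

There are therefore regular points $y^\pm$ with $f(y^+)-f(y^-)>4\kappa$. The values of $u$ on their shadows are separated by a gap of at least $2\kappa$. These shadows contain caps of radius $ce^{-a\eps r}\geq2\theta$. By \eqref{omega}, an affine function of $u$ has the required properties.
\end{proof}

We want walls on which the boundary functions of all nearby slow points are almost constant. We find them inside a random two-dimensional skeleton of the sphere. This discards part of each level set. We repeat the operation $J$ times, and later select a step at which not too much was discarded.

\begin{lemma}\label{iterate}
For $x\in\widetilde G$ there are continuous functions $u_{x,j}$ on $\p X$ $(0\leq j\leq J)$, compact connected sets $W_{x,j,t}\subset\p X$ $(1\leq j\leq J$, $0<t<1)$, and a set $Z_x\subset(0,1)$ of measure at most $e^{-2r}$, with the following properties.
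\begin{enumerate}
\item[(a)] $E_j(u_j)\leq e^{2\eps r}$. Moreover, $u_j\leq0$ on one cap of radius $\theta$ and $u_j\geq1$ on another.
\item[(b)] $u_{j-1}=t$ on $W_{j,t}$. If $t\notin Z_x$, then $W_{j,t}$ has diameter at least $\theta/2$. If in addition $t\in u_j(O(y,\ell))$, with $y\in B_{\rho_j}(x)$ and $\ell\leq\ell_j$, then $W_{j,t}$ meets $O(y,\ell+1)$.
\item[(c)] If $t\notin Z_x$, $x'\in\widetilde G$ and $d(x,x')\leq20r$, then $\osc(u_{x',j-1},W_{x,j,t})\leq e^{-2r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with Lemma \ref{start}, and suppose that $u_{x,j-1}$ has been defined for every $x\in\widetilde G$. Fix $x$, and put
\[
u=u_{x,j-1},\qquad\rho=\rho_{j-1}/2,\qquad\lambda=e^{-2a\rho_j}.
\]
Triangulate the round sphere $\p X$ by at most $C\lambda^{1-n}$ geodesic simplices of diameter at most $\lambda$. Apply a uniformly random rotation, and let $Y$ be the resulting $2$-skeleton.

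Let $v=u_{x',j-1}$, with $d(x,x')\leq20r$. For $y\in P_\rho$, \eqref{center} gives $O_x(y,1)\subset O_{x'}(y,2)$. By (a) and Cauchy--Schwarz,
\[
\sum_{y\in P_\rho}\osc(u,O_x(y,1))\osc(v,O_x(y,1))\leq e^{2\eps r}.
\]
A random great $2$-sphere meets a cap of radius $d$ with probability at most $Cd^{n-3}$. Since $n\geq4$, each of these shadows meets $Y$ with probability at most $Ce^{2h\rho_j-\rho}$. The expected sum, over all $x'$, of the areas of the compact sets $(u,v)(Y)\subset\IR^2$ is thus at most
\[
C\exp(20hr+2\eps r+2h\rho_j-\rho)\leq e^{-5r},
\]
because $\rho\geq10h\rho_j$.

Fix a rotation for which this sum is at most $e^{-5r}$. By Fubini's theorem, for $t$ outside a set of measure at most $e^{-3r}$, all the sets $v(Y\cap\{u=t\})$ have length at most $e^{-2r}$. We include the exceptional levels in $Z_x$.

Shrink the two caps of $u$ by $\lambda$, and let $F^\pm$ be the union of the edges of the simplices meeting the respective smaller cap. Apply Lemma \ref{walls} to $u$ on $Y$, and let $W_{j,t}$ be its walls. They are connected, so (c) holds.

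Define $u_j$ by barycentric interpolation of the values of $\phi$ at the vertices. It equals $0$ and $1$ on the smaller caps. Over all $J$ steps the radii of the caps decrease by less than $\theta$. Add to $Z_x$ the finitely many vertex values lying in $(0,1)$.

If $u_j(\xi)=t\in(0,1)$ is not a vertex value, a simplex containing $\xi$ has an edge $pq$ with $\phi(p)<t<\phi(q)$. This edge meets $W_{j,t}$. Hence $\{u_j=t\}$ lies within $\lambda$ of $W_{j,t}$. This level set has diameter at least $\theta$, and $\lambda$ is much smaller than both $\theta$ and $e^{-a\rho_j}$. This proves (b). It also shows that
\[
\osc(u_j,O(y,\ell_j))\leq\osc(u_{j-1},O(y,\ell_{j-1}))\qquad(y\in B_{\rho_j}(x)),
\]
which proves (a). Finally, $|Z_x|\leq Je^{-3r}\leq e^{-2r}$.
\end{proof}

\section{The Density of Slow Points}\label{density}

Choose $\lfloor e^r\rfloor$ disjoint open intervals $I\subset(0,1)$ of length $e^{-r}$, and put $\eta_j=10^{j-J}e^{-r}$. We record the places where two walls with levels in the same interval have just separated.

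\begin{define}
A \emph{marker} for $x\in\widetilde G$ is a tuple $(I,j,t,t',y,y')$, with $1\leq j\leq J$, such that
\begin{enumerate}
\item $t,t'\in I\setminus Z_x$ and $t'-t\geq6\eta_{j-1}$;
\item $y,y'\in B_{9r}(x)$ and $d(y,y')\leq3\eps r$;
\item $W_{j,t}$ meets $O(y,1)$, and $W_{j,t'}$ meets $O(y',1)$;
\item $|u_{j-1}-t|<\eta_{j-1}$ on $O(y,10)$, and $|u_{j-1}-t'|<\eta_{j-1}$ on $O(y',10)$.
\end{enumerate}
\end{define}

In particular, the two shadows in the last condition are disjoint.

\begin{lemma}\label{markers}
Let $A=\lceil e^{r/(4h)}\rceil$. For every $x\in\widetilde G$, at least $e^r/2$ of the intervals $I$ admit an index $j$ with the following properties.
\begin{enumerate}
\item[(a)] There are $A$ markers with these $I$ and $j$ whose points $y$ are $2$-separated.
\item[(b)] There are $z_1,z_2\in S_{3a\eps r}(x)$ such that $O(z_1,4)\cap O(z_2,4)=\emptyset$, and $W_{j,t}$ meets both $O(z_1,2)$ and $O(z_2,2)$ for every $t\in I\setminus Z_x$.
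\end{enumerate}
\end{lemma}

\begin{proof}
Put $d_j=r/(2h)+(J-j)\eps r$, so that $d_j<8r$. Discard every $I$ which contains an endpoint of one of the intervals
\[
u_j(O(z,1)),\qquad 0\leq j\leq J,\quad z\in P_{d_J}\cup P_{3a\eps r}.
\]
At most $Ce^{r/2}$ intervals are discarded. Fix one of the remaining $I$. If one of the displayed intervals meets $I$, it contains $I$.

By Lemma \ref{walls} on the sphere, each level $\{u_j=t\}$ with $t\in I$ contains a compact connected set of diameter at least $\theta$. Take two of its points at distance at least $\theta$, and choose $z_1,z_2\in P_{3a\eps r}$ whose shadows $O(z_i,1)$ contain them. The shadows $O(z_i,4)$ have diameter much smaller than $\theta$, so they are disjoint. Now Lemma \ref{iterate}(b) gives (b), for every $j\geq1$.

Let $N_j$ be the number of $y\in P_{d_j}$ with $|u_j(O(y,10))\cap I|\geq\eta_j$. The energy bound gives $N_0\leq e^{2\eps r}\eta_0^{-2}\leq e^{3r}$. A connected set of diameter $\theta$ meets at least $c\theta e^{d_J}$ of the shadows $O(y,1)$, $y\in P_{d_J}$. Thus $N_J\geq e^{r/(3h)}$. Since $J\eps/2>3$, there is a $j\geq1$ with
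\begin{equation}\label{pigeon}
N_{j-1}\leq e^{\eps r/2}N_j.
\end{equation}
Choose the largest such $j$. Then $N_j\geq N_J$.

Let $p$ be one of the points counted by $N_j$. The interval $u_j(O(p,10))\cap I$ has length at least $10\eta_{j-1}$. Choose in it $t,t'\notin Z_x$, at distance more than $\eta_{j-1}$ from its ends, with $t'-t\geq6\eta_{j-1}$.

The wall $W_{j,t}$ meets $O(p,11)$, and its diameter is much larger than $e^{-d_j}$. The function $\xi\mapsto d(p,\xi(d_j))$ therefore takes every value in $[23,24]$ on it. On each $O(y,1)$ with $y\in P_{d_{j-1}}$, this function oscillates by at most $Ce^{-\eps r}$. Say that $y\in P_{d_{j-1}}$ is \emph{below} $p$ if $[x,y]$ crosses $S_{d_j}(x)$ within distance $25$ of $p$. We have found at least $ce^{\eps r}$ points $y$ below $p$ for which $O(y,1)$ meets $W_{j,t}$.

For each of these points, either $|u_{j-1}-t|<\eta_{j-1}$ on $O(y,10)$, or $y$ is counted by $N_{j-1}$. The same discussion applies to $t'$. So either $p$ yields a marker with $y$ and $y'$ below $p$, or at least $ce^{\eps r}$ points below $p$ are counted by $N_{j-1}$.

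Each $y$ is below at most $C$ points $p$. By \eqref{pigeon}, the second alternative occurs for at most $Ce^{-\eps r/2}N_j\leq N_j/2$ points $p$. The remaining ones yield at least $cN_j\geq A$ markers with $2$-separated points $y$.
\end{proof}

From now on we consider only the markers selected in Lemma \ref{markers}, exactly $A$ for each retained pair $(x,I)$. Two markers, possibly for different points of $\widetilde G$, \emph{match} if they have the same index $j$, their points $y$ are at distance less than $1$, and so are their points $y'$.

\begin{lemma}\label{match}
Suppose a marker $(I,j,t,t',y,y')$ for $x$ matches a marker for $\bar x$. Then there is a point $z\in S_{3a\eps r}(\bar x)$ with
\[
|u_{x,j-1}(O_x(z,3))\cap I|\geq\eta_0.
\]
\end{lemma}

\begin{proof}
Use bars for the data of the second marker, and note that $d(x,\bar x)\leq18r+1$.

We claim that $d(\bar y,[x,\bar x])\geq2$. Otherwise, by thinness of the triangle $x,\bar x,\bar y'$, the point $\bar y$ is within $3$ of $[\bar x,\bar y']$ or of $[x,\bar y']$. In the first case $O_{\bar x}(\bar y,10)$ meets $O_{\bar x}(\bar y',10)$. In the second case $[x,y']$ passes within $5$ of $y$, so $O_x(y,10)$ meets $O_x(y',10)$. Both contradict the definition of a marker. In the same way, $d(\bar y',[x,\bar x])\geq2$.

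By \eqref{center}, $O_{\bar x}(\bar y,1)\subset O_x(y,10)$. Hence $u=u_{x,j-1}$ is within $\eta_{j-1}$ of $t$ at some point of $W_{\bar x,j,\bar t}$. By Lemma \ref{iterate}(c), it is within $2\eta_{j-1}$ of $t$ on the whole of this wall. Likewise, it is within $2\eta_{j-1}$ of $t'$ on $W_{\bar x,j,\bar t'}$.

Of the two points supplied for $(\bar x,\bar I)$ by Lemma \ref{markers}(b), at least one, say $z$, satisfies $d(z,[\bar x,x])\geq4$. Then $O_x(z,3)$ contains $O_{\bar x}(z,2)$, so it meets both walls. It is connected, so its image under $u$ contains $[t+2\eta_{j-1},t'-2\eta_{j-1}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rare}]
We may assume $G\neq\emptyset$. Modulo $\Gamma$, there are at least $e^rA\,\#G/2$ markers. For a small constant $c_0$, put
\[
Q=c_0\,e^rA\,e^{-3h\eps r}\,\frac{\#G}{\Vol(U)}.
\]
Call a marker \emph{popular} if it matches at least $Q$ markers, itself included.

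Attach to each marker the set $B_{1/2}(y)\times B_{1/2}(y')\subset X\times X$, whose volume is at least $c$. Two markers with the same index match whenever their sets meet. The sets of the unpopular markers therefore cover each point at most $JQ$ times. They lie in the set of pairs $(p,p')$ such that $p$ projects into $U$ and $d(p,p')\leq3\eps r+1$. The quotient of this set by $\Gamma$ has volume at most $Ce^{3h\eps r}\Vol(U)$. Integrating over the quotient shows that there are at most $CQe^{3h\eps r}\Vol(U)$ unpopular markers modulo $\Gamma$.

For $c_0$ small, at least half of the markers are thus popular. Consequently there are $x$ and $j$ such that at least $e^r/(4J)$ intervals $I$ have a popular marker for $x$ with index $j$.

A given marker matches at most two markers for any one point $\bar x$. Indeed, two such markers have their points $\bar y$ at distance less than $2$. They must therefore belong to different intervals, although their levels $\bar t$ differ by less than $\eta_{j-1}$.

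Let $P$ be a maximal $1$-separated subset of $B_{20r}(x)$, and put $u=u_{x,j-1}$. For each of our intervals $I$, Lemma \ref{match} applies to at least $Q/2$ distinct points $\bar x$. Each resulting $z$ is within $1$ of some $w\in P$, and each $w$ arises from at most $Ce^{3ah\eps r}$ points $\bar x$. Hence at least $cQe^{-3ah\eps r}$ points $w\in P$ satisfy $|u(O_x(w,4))\cap I|\geq\eta_0$. The intervals $I$ are disjoint, so
\[
e^{2\eps r}\geq\sum_{w\in P}\sum_I|u(O_x(w,4))\cap I|^2
\geq c\,e^rQe^{-3ah\eps r}\eta_0^2
\geq cAe^{-6ah\eps r}\frac{\#G}{\Vol(U)}.
\]
Since $(3+6ah)\eps<1/(4h)$, the proposition follows.
\end{proof}

\section{Peaking on Manifolds with Cusps}\label{peaking}

For $x\in M$, let $\beta(x)$ be the supremum of $|\alpha(x)|^2$ over the $L^2$-harmonic one-forms of norm at most one. We first show that the thin part contributes to $b^1$ at most a constant times its volume.

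\begin{lemma}\label{peak}
For $M$ as in Theorem \ref{A},
\[
b^1_2(M)\leq b^1(M)\leq C\Vol\{\inj<1\}+C\int_{\{\inj\geq1\}}\beta\,dv.
\]
\end{lemma}

\begin{proof}
If $F$ is locally Lipschitz and $dF\in L^2$, then $dF$ is orthogonal to all $L^2$-harmonic forms. To see this, truncate $F$ and multiply by cutoff functions whose energy tends to zero. Such cutoffs exist because $M$ is complete and has finite volume. In particular, an exact $L^2$-harmonic form vanishes, and $b^1_2\leq b^1$.

By the Margulis lemma \cite{BGS}, there is $\mu=\mu(n,a)\in(0,1)$ such that every component of $\{\inj<\mu\}$ is a proper subset of $M$ whose fundamental group has virtually nilpotent image in $\Gamma$. This image has Hirsch length at most $n$. Vanishing on a component thus imposes at most $n$ conditions on a class in $H^1(M;\IR)$.

Cover the compact set $Z=\{\mu/4\leq\inj\leq\mu/2\}$ by balls $B_1,\dots,B_m$ of radius $\mu/8$, centered at a maximal $\mu/8$-separated subset. They have bounded overlap, and $m\leq C\Vol\{\inj<1\}$. Let $T$ be the union of the components of $\{\inj<\mu\}$ which meet $\{\inj\leq\mu/2\}$. Each of these components meets $Z$, so there are at most $m$ of them.

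A class which vanishes on $T$ has a compactly supported representative. Projecting orthogonally to $dC_c^\infty(M)$ gives it an $L^2$-harmonic representative $\alpha$. Write $\alpha=df$ on $T$, with $f$ depending linearly on $\alpha$, and impose the conditions $\int_{B_i}f\,dv=0$. This leaves a space $V$ of harmonic forms with $\dim V\geq b^1(M)-(n+1)m$. By the Poincar\'e inequality, for $\alpha\in V$ we have
\[
\int_Zf^2dv\leq C\int_{\{\inj\geq\mu/8\}}|\alpha|^2dv.
\]

Let $\chi:M\to[0,1]$ be a $C$-Lipschitz function, equal to $1$ on $\{\inj\leq\mu/4\}$ and to $0$ on $\{\inj\geq\mu/2\}$. The identity $\int\langle\alpha,d(\chi f)\rangle dv=0$ now gives
\[
\int_M|\alpha|^2dv\leq C\int_{\{\inj\geq\mu/8\}}|\alpha|^2dv.
\]
Sum this over an orthonormal basis $\alpha_i$ of $V$. We have $\sum_i|\alpha_i(x)|^2\leq n\beta(x)$, and $\beta\leq C$ on $\{\inj\geq\mu/8\}$ by \eqref{interior}. The lemma follows.
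\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For a large integer $r$, put $M_r=\{Lr\leq\inj<L(r+1)\}$. If $x\in M_r$ and $\beta(x)>e^{-\eps r}$, then the lifts of $x$ are slow. Apply Proposition \ref{rare} to a maximal $1$-separated set of such points. Its $10r$-neighborhood lies in $\{\inj<3Lr\}$, because $\inj$ is $1$-Lipschitz. Since $\beta\leq C$ on $M_r$, we obtain
\[
\int_{M_r}\beta\,dv\leq Ce^{-\eps r}\Vol\{\inj<3Lr\}\leq Ce^{-\eps r/2}\int_Me^{-\delta\inj_x}dv,\qquad\delta=\frac{\eps}{6L}.
\]
Sum over $r$ and apply Lemma \ref{peak}. On the rest of $M$ the injectivity radius is bounded in terms of $n$ and $a$, so $e^{-\delta\inj}\geq c$ there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Put $t=\inj_{M_0}/2$. Points within distance $t$ of $M_0$ have injectivity radius at least $t$. The remaining parts of the cusps have volume at most $e^{-(n-1)t}\Vol(M)$. Thus $b^1(M)\leq Ce^{-\delta t}\Vol(M)$. As $V_{min}(M_0)\leq Ce^{2ht}$, we may take $\delta'=\delta/(2h)$.
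\end{proof}

\section{A Liouville Theorem for Universal Covers}\label{liouville}

Now let $N=\Gamma\backslash X$ be closed, with $n\geq4$ and $\sec\leq-1$. Fix $o\in X$, and write $|x|=d(o,x)$, $|\gamma|=|\gamma o|$ and $\Lambda=\operatorname{diam}(N)+2$. We use the rapid decay property of hyperbolic groups \cite{Jol,dlH}: there are constants $C,D$ such that all finitely supported functions $F_1,F_2$ on $\Gamma$ satisfy
\begin{equation}\label{RD}
\|F_1*F_2\|_2\leq C\|(1+|\cdot|)^DF_1\|_2\|F_2\|_2.
\end{equation}

\begin{theorem}\label{Liou}
Let $0<s<n-3$. A harmonic function $f$ on $X$ with $\int_X|df|^2e^{-s|x|}dv<\infty$ is constant.
\end{theorem}

For the rest of this section, suppose that $f$ is a nonconstant function of this kind. Constants may depend on $N$, $s$, $f$ and the objects fixed along the way.

\subsection{Boundary Values on a Generic Skeleton}

Let $\pi:SX\to X$ be the unit tangent bundle, and let $G_t$ be the geodesic flow. Choose vector fields $V_1,\dots,V_m$ spanning every tangent space of $SN$. Let $\Phi_\omega$ be the time one map of $\sum\omega_iV_i$, with $\omega$ uniformly distributed in a small ball of $\IR^m$. These maps are uniformly Lipschitz and close to the identity. The law of $\Phi_\omega(v)$ has a density which is bounded uniformly in $v$.

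Move a fine smooth triangulation of $SN$ by $\Phi_\omega$, lift it to $SX$, and let $Y$ be its $2$-skeleton. It is $\Gamma$-invariant, and it is simply connected because $SX\cong X\times S^{n-1}$.

For $y\in\Gamma o$ put $g(y)=\osc(f,B_{3\Lambda}(y))$. By \eqref{interior}, $\sum_yg(y)^2e^{-s|y|}<\infty$. For a subset $\tau$ of a simplex, put $|\tau|=d(o,\pi\tau)$ and
\begin{gather*}
\mathcal N_k(\tau)=\{y\in\Gamma o:d(y,\pi G_kv)\leq\Lambda\text{ for some }v\in\tau\},\\
q_k(\tau)=\sum_{y\in\mathcal N_k(\tau)}g(y)^2,\qquad b(\tau)=\sum_{k\geq0}q_k(\tau)^{1/2}.
\end{gather*}
If $b(\tau)<\infty$, the limit $u(v)=\lim_kf(\pi G_kv)$ exists uniformly on $\tau$, and
\begin{equation}\label{ub}
|u(v)-f(\pi w)|\leq2b(\tau)\qquad(v,w\in\tau).
\end{equation}
An edge $\tau$ is \emph{$\kappa$-outgoing} if $|\pi G_tv|\geq|\pi v|+t-\kappa$ for all $v\in\tau$ and $t\geq0$.

\begin{lemma}\label{generic}
For almost every $\omega$ the following hold.
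\begin{enumerate}
\item[(a)] The function $u$ is defined and continuous on $Y$. For every $\gamma\in\Gamma$, the set $(u,u\circ\gamma)(Y)\subset\IR^2$ has measure zero.
\item[(b)] For every $\kappa$, the sum of $e^{-s|\tau|}b(\tau)^2$ over the $\kappa$-outgoing edges is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
For a simplex $\tau$ of dimension $d\leq2$, we claim that
\begin{equation}\label{hit}
\mathbb P(y\in\mathcal N_k(\tau))\leq Ce^{-(n-1-d)k}.
\end{equation}
We may assume $k$ is large. If $y\in\mathcal N_k(\tau)$, some $v\in\tau$ makes an angle at most $Ce^{-k}$ with the unit vector field pointing to $y$. By Hessian comparison, this field is uniformly Lipschitz outside $B_1(y)$. Choose an $e^{-k}$-dense set of at most $Ce^{dk}$ points in the unperturbed simplex. One of them must be moved to within $Ce^{-k}$ of the graph of the field. This graph has codimension $n-1$, so for each point the probability is at most $Ce^{-(n-1)k}$. This proves \eqref{hit}.

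Fix a $2$-simplex $\tau$. Points of $\mathcal N_k(\tau)$ satisfy $|y|\leq k+C_\tau$, so $\mathbb Eq_k(\tau)\leq C_\tau e^{-(n-3-s)k}$. Almost surely, then, $q_k(\tau)$ decays exponentially for every $\tau$, and $u$ is continuous on $Y$.

For fixed $k$, cover $\tau$ by the sets $\tau_y=\{v\in\tau:d(y,\pi G_kv)\leq\Lambda\}$. By convexity of distance, a point of $\mathcal N_j(\tau)$ with $j\geq k$ belongs to $\mathcal N_j(\tau_y)$ for at most $C$ values of $y$. Summing the increments of $f$ from time $k$ on, and using Cauchy--Schwarz, we get
\[
\sum_y\osc(u,\tau_y)^2\leq C\sum_{j\geq k}(1+j)^2q_j(\tau)\longrightarrow0\qquad(k\to\infty).
\]
Since $\gamma\tau_y=(\gamma\tau)_{\gamma y}$, the same holds for $u\circ\gamma$. Thus $(u,u\circ\gamma)(\tau)$ has measure zero, which proves (a).

If $\tau$ is $\kappa$-outgoing and $y\in\mathcal N_k(\tau)$, thinness of triangles places $\pi\tau$ within $C_\kappa$ of $[o,y]$, at distance $k+O(1)$ from $y$. For given $y$ and $k$, this leaves a set of at most $C_\kappa$ edges, independent of $\omega$, all with $|\tau|\geq|y|-k-C$. By \eqref{hit}, the expectation of the sum in (b) is at most
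\[
C_\kappa\sum_k(1+k)^2e^{-(n-2-s)k}\sum_yg(y)^2e^{-s|y|}<\infty.\qedhere
\]
\end{proof}

Fix such an $\omega$. For $\Omega\subset SX$, let $[\Omega]$ be the union of the edges of all closed simplices which meet $\Omega$. It is connected if $\Omega$ is. For $\Theta\subset S_oX$, put
\[
\Theta_T=\{G_t\xi:\xi\in\Theta,\ t\geq T\}.
\]
As the triangulation is fine, every vector in $[(S_oX)_1]$ makes an angle at most $\pi/2$ with the outward radial direction. By comparison with the hyperbolic plane, all the edges of this set are $2$-outgoing.

\begin{lemma}\label{sides}
After an affine change of $f$, there are sets $\Theta^\pm\subset S_oX$ of positive measure, a number $T\geq1$, and connected sets $F^\pm\subset Y$ containing $[\Theta^\pm_T]$, such that $u<0$ on $F^-$ and $u>1$ on $F^+$.
\end{lemma}

\begin{proof}
Let $\mathcal J(\xi,t)$ be the volume density in polar coordinates at $o$. The weight $w=\mathcal Je^{-st}$ satisfies $\p_tw\geq2w$. Hence $f_\infty(\xi)=\lim_tf(\pi G_t\xi)$ exists for almost every $\xi$, and along each such ray
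\[
w(t)^{1/2}|f(t)-f_\infty|\leq\int_t^\infty e^{-(t'-t)}w(t')^{1/2}|\p_tf(t')|\,dt'.
\]
If $f_\infty$ were almost everywhere equal to a constant $c$, Young's inequality would give $\int(f-c)^2e^{-s|x|}dv<\infty$. This contradicts \eqref{mono}, since $f$ is nonconstant. We may therefore arrange that $\{f_\infty<0\}$ and $\{f_\infty>1\}$ have positive measure.

An edge $\tau$ belongs to $[\{\xi\}_1]$ for a set of $\xi$ of measure at most $Ce^{-(n-1)|\tau|}$. By Lemma \ref{generic}(b), $b(\tau)\to0$ along these edges for almost every $\xi$. By \eqref{ub}, $u$ tends to $f_\infty(\xi)$ along them. So for almost every $\xi$ with $f_\infty(\xi)<0$, there is an integer $T$ such that $[\{\xi\}_T]$ lies in one component of $\{u<0\}$.

There are countably many components and integers. One choice therefore works for a set $\Theta^-$ of positive measure. The construction of $\Theta^+$ is the same.
\end{proof}

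Apply Lemma \ref{walls} to $Y$, $u$ and $F^\pm$, obtaining $D_t$, $W_t$ and $\phi$. By \eqref{ub}, $\phi$ oscillates by at most $4b(\tau)$ on an edge $\tau$.

Let $\sigma$ be the shortest arc in $S_oX$ joining independent uniform points of $\Theta^-$ and $\Theta^+$. The law of its great circle has bounded density with respect to the uniform law. Consequently, for every simplex $\tau$,
\begin{equation}\label{cone}
\mathbb P(\tau\text{ is a face of a simplex meeting }\sigma_T)\leq Ce^{-(n-2)|\tau|}.
\end{equation}

\begin{lemma}\label{anchors}
There are finite connected subgraphs $K_1,K_2\subset Y$, each meeting $F^-$ and $F^+$, such that $m(\gamma)=\min_i\osc(u,\gamma K_i)$ satisfies
\[
\sum_{\gamma\in\Gamma}e^{-s|\gamma|}m(\gamma)^2<\infty.
\]
\end{lemma}

\begin{proof}
Two independent choices $\sigma^1,\sigma^2$ of the arc are almost surely disjoint, because $n-1\geq3$. Put $K_i=[G_t\sigma^i]$, for a large fixed $t\geq T$. Seen from $o$, the forward endpoints of the vectors of $K_i$ lie within $Ce^{-t}$ of $\sigma^i$. The two sets of endpoints are thus at positive distance from each other.

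For each $\gamma\neq1$, the direction of $\gamma^{-1}o$ is bounded away from one of these two sets. For the corresponding $i$ and all $v\in K_i$, comparison gives
\[
d(\gamma^{-1}o,\pi G_{t'}v)\geq d(\gamma^{-1}o,\pi v)+t'-\kappa\qquad(t'\geq0),
\]
with $\kappa$ independent of $\gamma$. Thus $\gamma K_i$ consists of $\kappa$-outgoing edges. Now apply \eqref{ub} and Lemma \ref{generic}(b).
\end{proof}

\subsection{Counting Splitting Triangles}

An ordered triangle $(v_1,v_2,v_3)$ of $Y$ \emph{splits} an interval $I=(p,q)\subset(0,1)$ if
\[
\phi(v_1)\leq p<\phi(v_2)<q\leq\phi(v_3).
\]

\begin{lemma}\label{sperner}
There are a finite set $Z\subset[0,1]$ and a constant $c>0$ such that, for every open interval $I\subset(0,1)$ disjoint from $Z$,
\[
\sum_{\tau\text{ splits }I}e^{-(n-2)|\tau|}\geq c.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of values of $\phi$ at the vertices of $[G_TS_oX]$. Color the vertices of $Y$ low, middle or high, according as $\phi\leq p$, $\phi\in I$ or $\phi\geq q$.

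By \eqref{cone} and Lemma \ref{generic}(b), for almost every $\sigma$ we have $b(\tau)\to0$ along the edges of $[\sigma_T]$. So for some $T'>T$, no edge of $[G_{T'}\sigma]$ joins a low vertex to a high one.

Take a simplicial approximation to the map $\sigma\times[T,T']\to SX$, $(\xi,t)\mapsto G_t\xi$, and pull back the colors. One lateral side of the rectangle is low and the other is high. The side $t=T$ has no middle vertex, and the side $t=T'$ has no low--high edge. The boundary thus has an odd number of low--high edges. As in Sperner's lemma, some triangle has all three colors.

The image of this triangle splits $I$ and is a face of a simplex meeting $\sigma_T$. Since such a triangle exists for almost every $\sigma$, the lemma follows from \eqref{cone}.
\end{proof}

Divide $(0,1)$ into $\ell$ open intervals of equal length, with $\ell$ large, and discard those which meet $Z$. If a triangle splits $I$, then $\phi(v_2)$ divides $I$ into a lower and an upper part. Choose one of these with length at least $1/(2\ell)$. The \emph{type} of the triangle consists of this choice, lower or upper, together with its $\Gamma$-orbit as an ordered triangle. There are finitely many types, and we fix a representative triangle for each orbit.

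We apply the pigeonhole principle twice, using $\sum t^{-2}<\infty$: first to the sum in Lemma \ref{sperner}, and then to the set of intervals. This gives a type, represented by $(v_1,v_2,v_3)$, an integer $t\geq1$, and at least $c\ell/t^2$ intervals $I$ for which
\[
A_I=\{\alpha\in\Gamma:|\alpha|\leq t,\ \alpha(v_1,v_2,v_3)\text{ splits $I$ with this type}\}
\]
has at least $ce^{(n-2)t}/t^2$ elements. These sets are disjoint, and their union $B$ satisfies
\begin{equation}\label{sizeB}
c\ell\,e^{(n-2)t}/t^4\leq\#B\leq Ce^{ht}.
\end{equation}
The constants do not depend on $\ell$, so $t\to\infty$ as $\ell\to\infty$. For $\alpha\in A_I$, let $L_\alpha\subset I$ be the chosen open part.

\begin{lemma}\label{nested}
Let $\alpha,\beta\in B$. Either $L_\alpha\subset u(\alpha\beta^{-1}K_i)$ for $i=1,2$, or $L_\beta\subset u(\beta\alpha^{-1}K_i)$ for $i=1,2$.
\end{lemma}

\begin{proof}
We treat the upper type. The lower type follows by passing to complements and exchanging $v_1$ and $v_3$.

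Put $D^\alpha_\lambda=\alpha^{-1}D_\lambda$. On its boundary, $u\circ\alpha=\lambda$. By Lemma \ref{generic}(a), the boundaries of $D^\alpha_\lambda$ and $D^\beta_\mu$ are disjoint for almost every $(\lambda,\mu)$. For $\lambda\in L_\alpha$ and $\mu\in L_\beta$, both sets contain $v_3$, and both omit $v_1$ and $v_2$. By Lemma \ref{walls}(c), they are nested for almost every such pair. By Fubini's theorem, after exchanging $\alpha$ and $\beta$ if necessary, for almost every $\lambda\in L_\alpha$ there is a $\mu\in L_\beta$ with $D^\beta_\mu\subset D^\alpha_\lambda$.

For almost every such $\lambda$, we can also choose $\nu\in(\phi(\beta v_1),\phi(\beta v_2))$ so that $D^\beta_\nu$ and $D^\alpha_\lambda$ have disjoint boundaries. Both sets contain $v_3$ and omit $v_1$, and only $D^\beta_\nu$ contains $v_2$. Hence
\[
\beta^{-1}F^+\subset D^\beta_\mu\subset D^\alpha_\lambda\subset D^\beta_\nu\subset Y\setminus\beta^{-1}F^-.
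\]
The connected set $\beta^{-1}K_i$ must therefore meet $\p D^\alpha_\lambda$. So the compact set $u(\alpha\beta^{-1}K_i)$ contains almost every point of $L_\alpha$, and hence all of it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Liou}]
At least $(\#B)^2/2$ ordered pairs $(\alpha,\beta)$ satisfy the first alternative of Lemma \ref{nested}. To such a pair associate $(I,\gamma)$, where $\alpha\in A_I$ and $\gamma=\alpha\beta^{-1}$. A given $(I,\gamma)$ arises at most $1_{A_I}*1_{B^{-1}}(\gamma)$ times. By \eqref{RD},
\[
\sum_I\|1_{A_I}*1_{B^{-1}}\|_2^2\leq Ct^{2D}(\#B)^2.
\]
By Cauchy--Schwarz, at least $c(\#B)^2/t^{2D}$ distinct pairs $(I,\gamma)$ arise.

If a given $\gamma$ occurs with $k$ intervals, then $m(\gamma)\geq k/(2\ell)$, because the intervals are disjoint. Using \eqref{sizeB}, we conclude that
\[
\sum_{|\gamma|\leq2t}m(\gamma)^2\geq\frac{c(\#B)^2}{\ell^2t^{2D}}\geq\frac{c\,e^{2(n-2)t}}{t^{2D+8}}.
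\]
Lemma \ref{anchors} bounds the left side by $Ce^{2st}$. Letting $\ell\to\infty$ gives a contradiction.
\end{proof}

\section{The Price Inequality and Finite Covers}\label{towers}

It remains to turn the Liouville theorem into an inequality on balls. Compactness gives an estimate at one fixed radius, and rapid decay allows us to iterate it.

\begin{proof}[Proof of Theorem \ref{C}]
On a ball, $\alpha=df$ with $f$ harmonic. Fix $s'\in(s,n-3)$. For every $\zeta>0$ there is an $R_0$ such that all harmonic functions on $B_{R_0}(o)$ satisfy
\begin{equation}\label{onescale}
\sup_{B_\Lambda(o)}|df|^2\leq\zeta\int_{B_{R_0}(o)}|df|^2e^{-s'|x|}dv.
\end{equation}
Otherwise, take counterexamples on larger and larger balls, normalized so that $f(o)=0$ and the left side is $1$. A subsequence converges to a nonconstant harmonic function which violates Theorem \ref{Liou}.

Let $F\subset B_\Lambda(o)$ be a Dirichlet domain. By \eqref{onescale} and the Riesz representation theorem, there is a kernel $\mathcal K$, independent of $f$, such that for $x\in F$,
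\[
df(x)=\int_{B_{R_0}(o)}\mathcal K(x,y)\,df(y)\,dv_y,\qquad\int|\mathcal K(x,y)|^2e^{s'|y|}dv_y\leq n\zeta.
\]
Extend $\mathcal K$ by zero, and put $k(\gamma)=\|\mathcal K\|_{L^2(F\times\gamma F)}$. This function is supported in $|\gamma|\leq R_0+\Lambda$, and $\sum k(\gamma)^2e^{s'|\gamma|}\leq C\zeta$.

Put $\tilde k(\gamma)=e^{s|\gamma|/2}k(\gamma)$. Since $s<s'$, \eqref{RD} shows that convolution by $\tilde k$ has norm at most $C\sqrt\zeta$, with $C$ independent of $R_0$. Fix $\zeta$ so that this norm is at most $1/2$. The convolution powers then satisfy
\begin{equation}\label{powers}
\|e^{s|\cdot|/2}k^{*i}\|_2\leq\|\tilde k^{*i}\|_2\leq2^{-i}.
\end{equation}

Let $f$ be harmonic with finite energy on $B_R(o)$, with $R$ large. Put $R'=R-R_0-2\Lambda$ and $E(\gamma)=\|df\|_{L^2(\gamma F)}$. Applying the reproducing formula to $f\circ\gamma$ gives
\[
E(\gamma)\leq\sum_{\gamma'}k(\gamma')E(\gamma\gamma')\qquad(|\gamma|\leq R').
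\]
Start from $\gamma=1$, and substitute this inequality repeatedly in every term with $|\gamma|\leq R'$. After $j$ steps,
\[
E(1)\leq\sum_{i=1}^j\ \sum_{R'<|\gamma|\leq R-\Lambda}k^{*i}(\gamma)E(\gamma)+\sum_{|\gamma|\leq R'}k^{*j}(\gamma)E(\gamma).
\]
Apply Cauchy--Schwarz and \eqref{powers}, and let $j\to\infty$. We obtain
\[
E(1)\leq e^{-sR'/2}\|df\|_{L^2(B_R(o))}.
\]
Any unit ball is covered by a bounded number of translates of $F$. Together with \eqref{interior}, this proves \eqref{price} for large $R$. For bounded $R$, \eqref{interior} alone suffices.

Finally, let $M$ be a finite cover of $N$, and let $\beta$ be as in Section \ref{peaking}. By \eqref{price}, and by \eqref{interior} at points with $\inj_N\leq\inj_x<1$, we have $\beta(x)\leq Ce^{-s\inj_x}$. For an orthonormal basis $\alpha_i$ of the harmonic one-forms on $M$,
\[
b^1(M)=\int_M\sum_i|\alpha_i|^2dv\leq n\int_M\beta\,dv\leq C\int_Me^{-s\inj_x}dv.\qedhere
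\]
\end{proof}

\begin{thebibliography}{DHT26}

\bibitem[And85]{And} M. T. Anderson, \emph{$L^2$ harmonic forms and a conjecture of Dodziuk--Singer}, Bull. Amer. Math. Soc. \textbf{13} (1985), 163--165.

\bibitem[BGS85]{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of nonpositive curvature}, Progress in Mathematics 61, Birkh\"auser, 1985.

\bibitem[BS85]{BS} J. Birman, C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology \textbf{24} (1985), 217--225.

\bibitem[BP03]{BP} M. Bourdon, H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003), 85--108.

\bibitem[Cho26]{Choi} S. Choi, \emph{Singer vanishing and Gal's conjecture}, arXiv:2612.19833.

\bibitem[CW03]{CW} B. Clair, K. Whyte, \emph{Growth of Betti numbers}, Topology \textbf{42} (2003), 1125--1142.

\bibitem[DW78]{DW} D. DeGeorge, N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. \textbf{107} (1978), 133--150.

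\bibitem[DHT26]{DHT} L. F. Di Cerbo, H. Hunter, A. K. Thrasher, \emph{Price inequality and the growth of harmonic functions on non-positively curved manifolds}, arXiv:2601.08804.

\bibitem[DS17]{DS17} L. F. Di Cerbo, M. Stern, \emph{Price inequalities and Betti number growth on manifolds without conjugate points}, arXiv:1704.06354.

\bibitem[DS19]{DS19} L. F. Di Cerbo, M. Stern, \emph{Harmonic forms, Price inequalities, and Benjamini--Schramm convergence}, arXiv:1909.05634.

\bibitem[DS20]{DS20} L. F. Di Cerbo, M. Stern, \emph{On the Betti numbers of finite volume real- and complex-hyperbolic manifolds}, arXiv:2009.11431.

\bibitem[DX84]{DX} H. Donnelly, F. Xavier, \emph{On the differential form spectrum of negatively curved Riemannian manifolds}, Amer. J. Math. \textbf{106} (1984), 169--185.

\bibitem[Dun85]{Dun} M. J. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. \textbf{81} (1985), 449--457.

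\bibitem[dlH88]{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{307} (1988), 771--774.

\bibitem[Jol90]{Jol} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

\bibitem[L\"uc94]{Luck} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem[OAI26]{OAI} OpenAI, \emph{The Singer conjecture in dimension four}, preprint, September 2026, \url{https://github.com/openai/math}.

\end{thebibliography}

\end{document}
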